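# Sharp rates for integrated volatility under infinite-variation jumps and rough volatility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the integrated volatility of an Itô semimartingale with infinite-variation jumps can be estimated from $n$ observations. Suppose the small jumps are close to $\beta$-stable and the volatility has regularity $\alpha\in[0,1/2]$. Then the minimax rate is $n^{-1/2}\vee n^{-(1+\alpha)(4-\beta)/(4+\beta)}$, so root-$n$ estimation is possible exactly when $\beta\le 4(1+2\alpha)/(3+2\alpha)$. Strictly below this threshold our estimator is also variance-efficient, with no symmetry assumption on the jumps. We also find the exact minimax rate over the Jacod–Reiß class of semimartingales with jump activity at most $r\in[1,2)$. It is $(\log n/n)^{1-r/2}$.

## 1. Introduction

Let $X$ be a real Itô semimartingale on $[0,1]$. Write $b_t$ for its drift, $c_t$ for its spot variance and $F_t(dx)\,dt$ for its jump compensator, with truncation function $x1_{\{|x|\le1\}}$. We observe $X_{i\Delta}$ for $0\le i\le n$, where $\Delta=1/n$, and estimate
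$$C=\int_0^1c_t\,dt .$$

A sequence $\varepsilon_n$ is a *lower rate* over a class of models if, for some $\delta>0$,
$$\liminf_n\ \inf_{\widehat C}\ \sup_X\ P(|\widehat C-C|\ge\delta\varepsilon_n)>0 .$$
It is the *minimax rate* if in addition some estimator has error $O_P(\varepsilon_n)$ uniformly over the class. All our upper bounds hold in $L^1$.

### 1.1 Previous results

**General jumps.** Jacod and Reiß [7] introduced the class $\mathcal S^r_A$ defined by
$$|b_t|+c_t+\int(|x|^r\wedge1)F_t(dx)\le A .$$
For $r<1$ its minimax rate is $n^{-1/2}$. For $r\ge1$, put $\gamma=1-r/2$. They showed that Mancini's truncated realized variance [11] attains $n^{-\gamma+\epsilon}$ for every $\epsilon>0$. They also showed that, for $r>1$, the minimax rate over the Lévy processes in $\mathcal S^r_A$ is $(n\log n)^{-\gamma}$, and they left the full class open [7, Remark 3.4].

Liu [10, Corollary 3.9] recently raised the lower bound over $\mathcal S_A^r$ to $n^{-\gamma}$. The exact rate remained unknown.

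**Locally stable jumps.** Faster rates are possible when the small jumps resemble those of a $\beta$-stable process, $1<\beta<2$. Call an estimator *efficient* if it has rate $n^{-1/2}$ and asymptotic variance $2\int_0^1c_t^2dt$, as realized variance does without jumps.

- Jacod and Todorov [8] attained the rate $n^{-1/2}$ for all $\beta$. Their estimator is efficient if the small jumps are symmetric or $\beta<3/2$.
- Amorino and Gloter [1] came close to the rate $n^{-1/2}$ by smooth truncation, for known $\beta<4/3$.
- Boniece, Figueroa-López and Han [3] obtained efficiency without symmetry for $\beta<8/5$, and left $\beta\ge8/5$ for future work.
- Mies [12] obtained efficiency for all $\beta$ when $X$ is a Lévy process.

The theorems of [3, 8] require the volatility to be an Itô semimartingale or to have the same $L^2$ modulus of continuity. This excludes rough volatility. To my knowledge, it was not known whether root-$n$ estimation survives without such an assumption.

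### 1.2 New results

Say that a process $Z$ satisfies $(H_\alpha)$ if, for all $t,t'$,
$$E\big[(|Z_t-Z_{t'}|-A|t-t'|^\alpha)_+^2\big]\le A|t-t'| .$$
For suitable $A$, this covers:

- processes with $\alpha$-Hölder paths;
- processes with $E|Z_t-Z_{t'}|^2\le A|t-t'|$, such as localized Itô semimartingales with jumps;
- rough processes with $\|Z_t-Z_{t'}\|_q\le K_q|t-t'|^H$ for all $q$, where $H>\alpha$.

Condition $(H_0)$ is no restriction on a $[0,A]$-valued process.

Fix $\beta\in(1,2)$, $r\in[0,1)$, $\alpha\in[0,1/2]$ and $A>0$, and put $\nu(dx)=|x|^{-1-\beta}dx$. Let $\mathcal L(\beta,r,\alpha,A)$ be the class of Itô semimartingales with
$$F_t(dx)=(a_t+\tilde a_t\operatorname{sgn}x)\,\nu(dx)+R_t(dx),\qquad|\tilde a_t|\le a_t,$$
where $R_t$ is a signed measure and:

- $|b_t|$, $c_t$, $a_t$ and $\int(|x|^r\wedge1)|R_t|(dx)$ are at most $A$;
- $c$ and $a$ satisfy $(H_\alpha)$, and the asymmetry $\tilde a$ satisfies $(H_{(\beta-1)/2})$.

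No independence between volatility, Brownian motion and jumps is assumed.

**Theorem 1.** Put $s=\max(r,\beta/2)$.

(a) The minimax rate over $\mathcal L(\beta,r,\alpha,A)$ is
$$n^{-1/2}\ \vee\ n^{-(1+\alpha)(2-s)/(2+\beta-s)} .$$
It equals $n^{-1/2}$ if and only if $\beta\le(1+2\alpha)(2-s)$.

(b) If $\beta<(1+2\alpha)(2-s)$, the estimator (10) below is efficient. That is, $\sqrt n(\widehat C-C)$ converges stably to a centered mixed normal law with variance $2\int_0^1c_t^2dt$.

(c) The lower bound in (a) already holds for models $X=\int\sqrt c\,dW+J$ in which $J$ is a symmetric pure-jump Lévy process, $c$ has $\alpha$-Hölder paths, and $(c,J)$ is independent of $W$. If $r\le\beta/2$, then $J$ can be taken exactly stable, with unknown scale.

The case $r\le\beta/2$ includes tempered stable jumps. There the rate is the one in the abstract, and the largest index allowing root-$n$ estimation is as follows.

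| regularity $\alpha$ | $0$ | $1/10$ | $1/4$ | $1/2$ |
|---|---|---|---|---|
| critical $\beta$ | $4/3$ | $3/2$ | $12/7$ | every $\beta<2$ |

With $\alpha=1/2$, part (b) gives efficiency for asymmetric jumps of every index $\beta\in(1,2)$. This removes the restriction $\beta<8/5$ of [3]. Our remainder $R_t$ is controlled in total variation, whereas [8] controls its tail function, so our class does not contain every model of [8].

For the second result, let $\mathcal S^{r,\alpha}_A$ consist of the members of $\mathcal S^r_A$ with $|c_t-c_{t'}|\le A|t-t'|^\alpha$. Thus $\mathcal S_A^{r,0}=\mathcal S_A^r$.

**Theorem 2.** Let $r\in[1,2)$, $\gamma=1-r/2$, $\alpha\in[0,1]$ and $A>0$.

(a) If $\alpha<\gamma$, the minimax rate over $\mathcal S^{r,\alpha}_A$ is $(\log n/n)^\gamma$. In particular, this is the minimax rate over $\mathcal S_A^r$. Smoothly truncated realized variance attains it.

(b) If $\alpha\ge\gamma$, the minimax rate is $n^{-\gamma}$. Bipower variation, with increments capped at 1, attains it.

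So root-$n$ estimation over $\mathcal S^r_A$ fails even at $r=1$. The lower bound in (b) is due to Liu [10]; we include a short proof for completeness.

### 1.3 Method

Our starting point is the idea of Todorov and Tauchen [13]. Under local stability, one variation statistic computed at different sampling frequencies obeys a known scaling law, and a ratio of such statistics reveals the activity index without knowledge of the stochastic scale. They use this to estimate the activity of pure-jump processes.

We apply it to jumps hidden beneath a Brownian component. Comparing frequencies cancels the interactions between jumps and diffusion to any prescribed order. A ratio then estimates the index and removes the remaining bias. The lower bound uses the same self-similarity in reverse: if volatility rises in proportion to each squared jump, the data look as though the stable scale had changed.

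Other ingredients also have precedents. Multiscale bias cancellation appears in [14] and, for jump activity, in Bull [5]. The three-threshold correction comes from [8, 3], and smooth truncation is used in [1]. The invariance of power laws under random multiplication goes back to Breiman [4]. Volatility driven by squared jumps resembles the COGARCH model [9].

**Notation.** Constants in $\lesssim$ depend only on the class and on fixed tuning constants. We write $O_1(x)$ for a random variable whose $L^1$ norm is $\lesssim x$. Throughout, $n$ is large.

## 2. A decomposition of truncated variation

Fix a smooth, odd, nondecreasing function $\chi$ that equals $x$ on $[-1,1]$ and is constant on $[2,\infty)$. Put $f=\chi^2$ and $f_u(x)=u^2f(x/u)$, so that $\|f_u^{(l)}\|_\infty\lesssim u^{2-l}$. Define
$$V(u,h)=\sum_{i=1}^{\lfloor1/h\rfloor}f_u(X_{ih}-X_{(i-1)h}).$$
We always assume that $h$ is sufficiently small and that
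$$64(A\vee1)\,h\log(1/h)\le u^2\le1. \tag{1}$$

Both classes satisfy
$$\int(x^2\wedge u^2)F_t(dx)+u\int_{u<|x|\le1}|x|F_t(dx)\lesssim u^{2-p}, \tag{2}$$
with $p=\beta$ in Theorem 1 and $p=r$ in Theorem 2.

Let $\bar b$ be a bounded predictable process, to be chosen later. Put $X'=\int\bar b_t\,dt+X^c$, where $X^c$ is the continuous martingale part of $X$. Write
$$\underline t=h\lfloor t/h\rfloor,\qquad t_h=h\lfloor1/h\rfloor,\qquad Y_t=X_t-X_{\underline t},\qquad Y'_t=X'_t-X'_{\underline t}.$$
By Itô's formula, the realized variance $Q_h$ of $X'$ at step $h$ satisfies
$$Q_h=\int_0^{t_h}c_t\,dt+2\int_0^{t_h}Y'_t\,dX'_t=C+O_1(\sqrt h). \tag{3}$$
Finally, let $\partial$ denote differentiation in $x$, and set
$$\mathcal A_tg(x)=b_tg'(x)+\tfrac12c_tg''(x)+\int\big[g(x+y)-g(x)-y1_{\{|y|\le1\}}g'(x)\big]F_t(dy).$$

**Lemma 3.** We have $P(|Y_t|>u)\lesssim hu^{-p}$ and $E(Y_t^2\wedge u^2)\lesssim h$. Moreover,
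$$V(u,h)=Q_h+\int_0^{t_h}\big[(\mathcal A_t-\bar b_t\partial)f_u(Y_t)-c_t\big]dt+O_1(u^{2-p/2}).$$

*Proof.* By (2), $Y_t-Y_t'$ is the sum of three terms:

- compensated jumps of size at most $u$, with variance $\lesssim hu^{2-p}$;
- a drift of size $\lesssim hu^{1-p}$;
- larger jumps, which are present with probability $\lesssim hu^{-p}$.

Since $h\le u^p$, it follows that $E[(Y_t-Y_t')^2\wedge u^2]\lesssim hu^{2-p}$. The exponential inequality for continuous martingales and (1) give
$$P(|Y_t'|>u/2)\le2e^{-u^2/(32Ah)}\le2h^2.$$
Also $E|Y'_t|^4\lesssim h^2$. These bounds prove the first two claims. Because
$$|f_u'(Y_t)-2Y_t'|\lesssim|Y_t-Y_t'|\wedge u+|Y_t'|1_{\{|Y'_t|>u\}},$$
they also give $E(f_u'(Y_t)-2Y_t')^2\lesssim hu^{2-p}\le u^{4-p}$.

Apply Itô's formula to $f_u(Y)$ on each block and subtract (3). Besides the stated integral, two terms remain. The first is $\int_0^{t_h}(f_u'(Y_t)-2Y'_t)\,dX'_t$, which is $O_1(u^{2-p/2})$ by the last bound. The second is a compensated jump integral with integrand $\lesssim u(|y|\wedge u)$. By (2), its variance is $\lesssim u^{4-p}$. ∎

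## 3. The upper bounds in Theorem 1

### 3.1 Expansion in the sampling step

Put $\tau=h/u^2\le1$, $\kappa=\int f\,d\nu$ and
$$B(u)=\kappa u^{2-\beta}\int_0^1a_t\,dt .$$
From now on in this section, take
$$\bar b_t=b_t+\frac{2\tilde a_t}{\beta-1}-\int_{|y|\le1}yR_t(dy).$$

**Proposition 4.** Fix $M\ge1$. There are random variables $\Gamma_j(u)$, not depending on $h$, such that uniformly over $\mathcal L(\beta,r,\alpha,A)$,
$$V(u,h)=Q_h+B(u)+\sum_{j=1}^Mh^j\Gamma_j(u)+O_1(\mathcal E),$$
where
$$\mathcal E=\mathcal E(u,h)=u^{2-s}+h^{1+\alpha}u^{-\beta}+\sqrt h\,\tau^{(\beta-1)/2}+\tau^{M+1}.$$

*Proof.* Since $h\le u^2\le1$ and $1<\beta<2$, each of the following quantities is $\lesssim\mathcal E$:
$$h,\quad u^{3-\beta},\quad hu^{-\beta/2},\quad h^{\beta/2}u^{1-\beta},\quad\tau\sqrt h,\quad\tau u^{2-\beta}\big(h^\alpha+h^{(\beta-1)/2}\big). \tag{4}$$
If $Z$ satisfies $(H_\alpha)$, then for every random variable $U$ the Cauchy–Schwarz inequality gives
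$$E|(Z_t-Z_{\underline t})U|\lesssim h^\alpha\|U\|_1+\sqrt h\,\|U\|_2. \tag{5}$$

*Step 1: scaling.* Define
$$Lg(x)=\int[g(x+y)-g(x)-yg'(x)]\,\nu(dy),$$
and define $\tilde L$ in the same way with $\operatorname{sgn}(y)\nu(dy)$. Then $\mathcal A_t=\bar b_t\partial+\mathcal G_t+\mathcal R_t$, where
$$\mathcal G_t=\tfrac12c_t\partial^2+a_tL+\tilde a_t\tilde L,\qquad\mathcal R_tg(x)=\int[g(x+y)-g(x)]R_t(dy).$$
The operators $L$ and $\tilde L$ preserve $C_b^\infty$ and commute with $\partial$. They are self-similar: $L[g(\cdot/u)]=u^{-\beta}(Lg)(\cdot/u)$, and likewise for $\tilde L$. The remainder satisfies
$$\|\mathcal R_t[g(\cdot/u)]\|_\infty\lesssim u^{-r}(\|g\|_\infty+\|g'\|_\infty).$$

Put $G_{j,t}=\mathcal G_t^jf_u$. By induction on $j\ge1$,
$$G_{j,t}(x)=u^{2-2j}\Big[(c_t/2)^jf^{(2j)}(x/u)+u^{2-\beta}g_{j,t}(x/u)\Big]. \tag{6}$$
Here $g_{j,t}$ is a finite linear combination of fixed $C_b^\infty$ functions, with coefficients polynomial in $(c_t,a_t,\tilde a_t,u^{2-\beta})$.

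Since $f$ is even, $G_{1,t}(0)=c_t+\kappa a_tu^{2-\beta}$. Put $H_t=G_{1,t}-G_{1,t}(0)$. Lemma 3 and the bound $\|\mathcal R_tf_u\|_\infty\lesssim u^{2-r}$ give
$$V(u,h)=Q_h+B(u)+\int_0^{t_h}H_t(Y_t)\,dt+O_1(\mathcal E). \tag{7}$$

*Step 2: freezing the coefficients.* Write $H_t=c_tk_1+a_tk_2+\tilde a_tk_3$ with deterministic functions $k_i$. Since $f''=2$ on $[-1,1]$ and $Lf$ is even,
$$|k_1(x)|\lesssim1_{\{|x|>u\}},\qquad|k_2(x)|\lesssim u^{-\beta}(x^2\wedge u^2),\qquad|k_3(x)|\lesssim u^{1-\beta}(|x|\wedge u).$$
Lemma 3 therefore gives
$$\|k_1(Y_t)\|_1+\|k_2(Y_t)\|_1\lesssim hu^{-\beta},\qquad\|k_3(Y_t)\|_1\lesssim\sqrt h\,u^{1-\beta},$$
and $\|k_i(Y_t)\|_2\lesssim\sqrt h\,u^{-\beta/2}$ for all three functions. By (5) and (4),
$$E|H_t(Y_t)-H_{\underline t}(Y_t)|\lesssim h^{1+\alpha}u^{-\beta}+h^{\beta/2}u^{1-\beta}+hu^{-\beta/2}\lesssim\mathcal E .$$

The integral of $H_{\underline t}(Y_t)$ over one block has second moment $\lesssim h^3u^{-\beta}$. Replace each block integral by its conditional expectation at the start of the block. The errors are martingale differences, so their sum is $O_1(hu^{-\beta/2})=O_1(\mathcal E)$.

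*Step 3: expanding the conditional expectations.* Fix a grid point $t$. For $0\le v<h$, put
$$m_j(v)=E[G_{j,t}(Y_{t+v})\mid\mathcal F_t],\qquad e_j(v)=(\mathcal A_{t+v}-\mathcal G_t)G_{j,t}(Y_{t+v}).$$
Itô's formula gives
$$m_j(v)=G_{j,t}(0)+\int_0^vm_{j+1}(w)\,dw+\int_0^vE[e_j(w)\mid\mathcal F_t]\,dw. \tag{8}$$

For $j\ge1$, the function $f^{(2j)}$ is constant on $[-1,1]$. Also $P(|Y_{t+v}|>u)\lesssim u^{2-\beta}$. Hence (6) yields
$$E|\partial^lG_{j,t}(Y_{t+v})|\lesssim u^{2-2j-l}\,u^{2-\beta}\qquad(l=1,2).$$
It also yields the uniform bounds
$$|\partial^2G_{j,t}|\lesssim u^{-2j},\qquad|LG_{j,t}|+|\tilde LG_{j,t}|\lesssim u^{2-2j-\beta},\qquad|\mathcal R_{t+v}G_{j,t}|\lesssim u^{2-2j-r}.$$
Applying (5) to the increments of $c$, $a$ and $\tilde a$, we obtain
$$h^jE|e_j(v)|\lesssim\tau^j\Big[u^{3-\beta}+u^{2-\beta}\big(h^\alpha+h^{(\beta-1)/2}\big)+\sqrt h+u^{2-r}\Big]\lesssim\mathcal E .$$
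In addition, $h^{M+1}|m_{M+2}|\lesssim\tau^{M+1}$. Iterating (8) for $j=1,\dots,M+1$ therefore gives
$$E[H_t(Y_{t+v})\mid\mathcal F_t]=\sum_{j=1}^M\frac{v^j}{j!}G_{j+1,t}(0)+O_1(\mathcal E).$$

*Step 4: summation.* Integrate over $v$ and sum over the blocks. The integral in (7) equals
$$\sum_{j=1}^M\frac{h^j}{(j+1)!}\int_0^{t_h}G_{j+1,\underline t}(0)\,dt+O_1(\mathcal E).$$
By (6), $h^jG_{j+1,t}(0)=\tau^ju^{2-\beta}g_{j+1,t}(0)$ for $j\ge1$. The last factor is a bounded Lipschitz function of $(c_t,a_t,\tilde a_t)$. By (5) and (4), replacing $\underline t$ by $t$ and $t_h$ by 1 costs $O_1(\mathcal E)$. The proposition follows with
$$\Gamma_j(u)=\frac1{(j+1)!}\int_0^1G_{j+1,t}(0)\,dt .\qquad∎$$

### 3.2 The estimator

Take an integer $N\ge2$. Use the sampling steps $h_0=\Delta$ and $h_l=lN\Delta$ for $1\le l\le M$, with the Lagrange weights
$$w_l=\prod_{m\ne l}\frac{h_m}{h_m-h_l}.$$
These satisfy $\sum_lw_l=1$ and $\sum_lw_lh_l^j=0$ for $1\le j\le M$. For $l\ge1$, the factor with $m=0$ is $1/(1-lN)$ and the other factors do not depend on $N$. Hence $|w_l|\lesssim1/N$ for $l\ge1$, and $|w_0|\lesssim1$.

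Put $U(u)=\sum_lw_lV(u,h_l)$ and $Q^*=\sum_lw_lQ_{h_l}$. By (3),
$$Q^*-Q_\Delta=\sum_{l\ge1}w_l(Q_{h_l}-Q_\Delta)=O_1\big(\sqrt{\Delta/N}\big). \tag{9}$$
So if $N\to\infty$, the coarse frequencies add no asymptotic variance.

Let $D_1=U(2u)-U(u)$ and $D_2=U(4u)-U(2u)$. Their ratio serves as an estimate of $q=2^{2-\beta}$. Fix $q_0\in(1,q]$, and let $\hat q$ be the projection of $D_2/D_1$ onto $[q_0,2]$, with $\hat q=2$ if $D_1=0$. Define
$$\widehat C=U(u)-\frac{D_1}{\hat q-1}. \tag{10}$$

Put $\mathcal E^*=\mathcal E(u,MN\Delta)$. Proposition 4 gives
$$U(2^iu)=Q^*+q^iB(u)+O_1(\mathcal E^*),\qquad i=0,1,2.$$
Consequently,
$$U(u)-\frac{D_1}{q-1}=Q^*+O_1(\mathcal E^*),\qquad D_2-qD_1=O_1(\mathcal E^*).$$
Projection is a contraction, so $|D_1|\,|\hat q-q|\le|D_2-qD_1|$. Both $q$ and $\hat q$ are at least $q_0>1$. With (9), this proves
$$\widehat C=Q_\Delta+O_1\big(\mathcal E^*+\sqrt{\Delta/N}\big). \tag{11}$$

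It remains to choose the tuning. We take $u=n^{-\varpi}$ with $\varpi<1/2$, and $M$ with $(M+1)(1-2\varpi)\ge1$. In both cases below, (1) holds for all thresholds and steps used.

*Case $\beta\ge(1+2\alpha)(2-s)$.* Take $N=2$ and
$$\varpi=\frac{1+\alpha}{2+\beta-s}\le\frac1{2(2-s)}<\frac12 . \tag{12}$$
Then $\Delta^{1+\alpha}u^{-\beta}=u^{2-s}\ge\sqrt\Delta$. By (11) and (3), $E|\widehat C-C|\lesssim u^{2-s}$, which is the rate in (a).

*Case $\beta<(1+2\alpha)(2-s)$.* Take $N=\lceil\log n\rceil$ and any $\varpi$ in the nonempty range
$$\frac1{2(2-s)}<\varpi<\min\Big(\frac12,\frac{1+2\alpha}{2\beta}\Big).$$
Every term of $\mathcal E^*$ is then $o(\sqrt\Delta)$. Hence $\sqrt n\,E|\widehat C-Q_\Delta|\to0$ uniformly over the class, and (3) gives the upper bound in (a).

For a continuous Itô semimartingale with bounded drift and spot variance, $\sqrt n(Q_\Delta-C)$ converges stably to the centered mixed normal law with variance $2\int_0^1c_t^2dt$ [6, Theorem 5.4.2]. Applying this to $X'$ proves (b). ∎

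In the second case, a tuning that is valid for one index is valid for all smaller indices above 1. So efficiency requires only a suitable upper bound on $\beta$.

## 4. The lower bound in Theorem 1

### 4.1 Two tools

**Two-point bound.** Suppose $X^0$ and $X^1$, which may depend on $n$, satisfy the following:

- their observation laws are within total variation distance $1/2$;
- $C(X^0)$ is deterministic;
- $P(|C(X^1)-C(X^0)|\ge2\varepsilon_n)\to1$.

Then $\varepsilon_n$ is a lower rate. Indeed, by considering the event $\{|\widehat C-C(X^0)|<\varepsilon_n\}$, one sees that the two error probabilities sum to at least $1/2-o(1)$.

Two Brownian motions whose variances differ by a small multiple of $n^{-1/2}$ give the classical lower rate $n^{-1/2}$. Adding the same independent stable process to both does not increase their distance.

**Volatility bumps.** Let $\psi$ be the symmetric tent function on $[1/2,1]$ with height 4, so that $\int\psi=1$. Consider
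$$c_t=1+z_i\,\psi(nt-i+1),\qquad(i-1)\Delta\le t\le i\Delta, \tag{13}$$
where $|z_i|\le z\le1/8$ and $z_i$ is known at time $(i-\frac12)\Delta$. Then $c$ is adapted and takes values in $[1/2,3/2]$. It is $16nz$-Lipschitz and oscillates by at most $8z$. Its $\alpha$-Hölder constant is therefore at most $16zn^\alpha$.

### 4.2 Construction

We may assume $\beta>(1+2\alpha)(2-s)$. Take $u=n^{-\varpi}$ as in (12), and put $\theta=\theta_0u^{\beta-s}$ for a small constant $\theta_0>0$. Then $n\theta u^2=\theta_0n^{-\alpha}$.

Let $J$ be the symmetric stable process with Lévy measure $\nu$, independent of a Brownian motion $W$. Let $\Xi_i$ be the sum of $\theta f_u(y)$ over the jumps $y$ of $J$ in the first half of the $i$th sampling interval. Define
$$X^1=\int\sqrt c\,dW+J,$$
where $c$ is given by (13) with $z_i=n(\Xi_i\wedge K\theta u^2)$. The constant $K$ is chosen next and does not depend on $\theta_0$. The Hölder constant of $c$ is at most $16K\theta_0$.

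*Step 1: the cap is inactive with high probability.* Put $\Xi_i'=\Xi_i/(\theta u^2\|f\|_\infty)$. This is a Poisson sum of terms in $[0,1]$. For $\lambda>0$, the exponential formula gives
$$\log Ee^{\lambda\Xi'_i}\lesssim e^\lambda\Delta u^{-\beta}\le e^\lambda n^{-(1-\beta/2)}.$$
Choose $e^\lambda=n^{1-\beta/2}$ and $K=4\|f\|_\infty/(2-\beta)$. Markov's inequality gives $P(\Xi_i>K\theta u^2)\lesssim n^{-2}$. So with probability $1-O(1/n)$, no cap is active and $C(X^1)=1+\sum_i\Xi_i$.

This sum has mean $\kappa\theta u^{2-\beta}/2$ and variance $\lesssim\theta^2u^{4-\beta}$. Therefore
$$C(X^1)=1+\tfrac12\kappa\theta_0u^{2-s}(1+o_P(1)). \tag{14}$$

*Step 2: without the cap, the observations are those of a Lévy process.* Conditionally on $J$, the Brownian integrals over the sampling intervals are independent centered Gaussians with variances $\Delta+\Xi_i$. So the observed increments are i.i.d., with log-characteristic function
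$$-\frac{\Delta\xi^2}2+\frac\Delta2\int(\cos\xi y-1)\,\nu(dy)+\frac\Delta2\int\big(e^{-\theta f_u(y)\xi^2/2}\cos\xi y-1\big)\nu(dy).$$
These are exactly the increments of the symmetric Lévy process $X^*$ with Gaussian variance 1 and Lévy measure $(\nu+\nu^*)/2$. Here $\nu^*$ is the image of $\nu\otimes\mathcal N(0,\theta)$ under
$$(y,\eta)\mapsto y+\eta\,u\chi(y/u).$$

*Step 3: $\nu^*$ is nearly a multiple of $\nu$.* Let $\eta\sim\mathcal N(0,\theta)$ and $m=E|1+\eta|^\beta\in[1,2]$. We claim that
$$\nu^*=(m+\phi)\nu+\nu',\qquad|\phi(x)|\lesssim\theta1_{\{|x|>u/2\}},\qquad|\nu'|(\mathbb R)\to0. \tag{15}$$

First take $u=1$. For $|\eta|\le\eta_0$, where $\eta_0\le1/2$ is a small constant, the map $y\mapsto y+\eta\chi(y)$ is a diffeomorphism of $\mathbb R$. Let $y=y(\eta,x)$ be its inverse. The image of $\nu$ under this map has density
$$\Phi(\eta,x)=\frac{(1+\eta\chi(y)/y)^{1+\beta}}{1+\eta\chi'(y)}$$
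with respect to $\nu$. We have $\partial_\eta y=-\chi(y)/(1+\eta\chi'(y))$, and both $\chi(y)$ and $\chi(y)/y$ belong to $C_b^\infty$. So $\partial_\eta^2\Phi$ is uniformly bounded.

Moreover, $\Phi(0,x)=1$ for all $x$, and $\Phi(\eta,x)=(1+\eta)^\beta$ for $|x|\le1/2$. Taylor's formula and the symmetry of $\eta$ show that
$$\phi(x):=E\big[(\Phi(\eta,x)-(1+\eta)^\beta)1_{\{|\eta|\le\eta_0\}}\big]$$
is $O(\theta)$ and vanishes for $|x|\le1/2$.

For $|\eta|>\eta_0$, compare the map with $y\mapsto(1+\eta)y$, which sends $\nu$ to $|1+\eta|^\beta\nu$. The two maps agree on $[-1,1]$. So the remaining signed measure $\nu'$ has total variation at most $2\nu(|y|>1)P(|\eta|>\eta_0)$.

Rescaling to general $u$ gives $|\nu'|(\mathbb R)\lesssim u^{-\beta}e^{-\eta_0^2/(2\theta)}$. This tends to zero because $\theta$ decays polynomially in $n$, and (15) follows.

*Step 4: the second model.* Put $a=(1+m)/2$. By (15), the Lévy measure of $X^*$ is $a\nu+R$, where $R=(\phi\nu+\nu')/2$.

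Suppose $r>\beta/2$, so that $s=r$. Then
$$\int(|x|^r\wedge1)|R|(dx)\lesssim\theta u^{r-\beta}+o(1)=\theta_0+o(1).$$
We take $X^0=X^*$.

Suppose instead $r\le\beta/2$. Let $X^0$ be the symmetric Lévy process with Gaussian variance 1 and Lévy measure $a\nu$. Poisson random measures with intensities $\mu_0$ and $\mu_1$ have Hellinger affinity $e^{-\mathsf H^2/2}$, where $\mathsf H^2=\int(\sqrt{d\mu_0}-\sqrt{d\mu_1})^2$. Their total variation distance is thus at most $\mathsf H$. For the jump measures of $X^0$ and $X^*$,
$$\mathsf H^2\lesssim\int\phi^2d\nu+|\nu'|(\mathbb R)\lesssim\theta^2u^{-\beta}+o(1)=\theta_0^2+o(1).$$
By symmetry, both processes are the same function of their jump measure and an independent Brownian motion. So their laws are within distance $\mathsf H$ too.

In both cases, for small $\theta_0$, the observation laws of $X^0$ and $X^1$ are within distance $1/2$. Taking $\theta_0$ small and multiplying both processes by a small constant puts them in $\mathcal L(\beta,r,\alpha,A)$. Before this rescaling $C(X^0)=1$, so (14) shows that $u^{2-s}$ is a lower rate. This completes (a) and proves (c). ∎

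## 5. Proof of Theorem 2

A martingale with $c_t+\int|x|^rF_t(dx)$ bounded by a constant has bounded drift, because $r\ge1$. A fixed small multiple of it therefore lies in $\mathcal S_A^r$. The same rescaling reduces the Hölder constant of $c$. So in the lower bounds we may ignore the value of $A$.

### 5.1 The upper bound in (a)

Apply Lemma 3 with $\bar b=b$, $h=\Delta$ and $u^2=64(A\vee1)\Delta\log n$.

The term $c_t(f_u''(Y_t)/2-1)$ is bounded and vanishes for $|Y_t|\le u$. It is therefore $O_1(\Delta u^{-r})=O_1(u^{2-r})$.

The integrand in the jump part of $\mathcal A_tf_u$ is $\lesssim y^2\wedge u|y|\le u^{2-r}|y|^r$ for $|y|\le1$, and $\lesssim u^2$ for $|y|>1$. With (3), we conclude that
$$E|V(u,\Delta)-C|\lesssim\sqrt\Delta+u^{2-r}\lesssim(\log n/n)^\gamma .$$

### 5.2 The lower bound in (a)

We construct a continuous martingale that imitates a Lévy process with jumps. Choose $\alpha'\in(\alpha,\gamma)$ and $0<\delta<(\gamma-\alpha')/4$. Put
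$$\rho=n^{-\alpha'},\qquad\ell=\delta\sqrt{\log n},\qquad\lambda=n^{-\gamma}\ell^{-r},\qquad y_n=2\sqrt{\log n}.$$

Let $X^0$ be a standard Brownian motion plus an independent symmetric compound Poisson process with jumps $\pm\ell\sqrt\Delta$ and total rate $n\lambda$. Then $\int|x|^rF(dx)=1$ and $C(X^0)=1$. Its increments, divided by $\sqrt\Delta$, have characteristic function $e^{-\xi^2/2}\Lambda(\xi)$, where
$$\Lambda(\xi)=\exp\{\lambda(\cos\ell\xi-1)\}.$$

*Step 1: an auxiliary function.* Write $\omega=\rho\xi^2/2$ and define
$$\Psi(\xi)=\frac{\cosh\omega-\Lambda(\xi)}{\sinh\omega}=\tanh\frac\omega2+\frac{1-\Lambda(\xi)}{\sinh\omega}.$$
The singularity at zero is removable, with $\Psi(0)=\lambda\ell^2/\rho$.

Consider the strip $|\operatorname{Im}\xi|\le2y_n$. If $|\omega|\le1$, then $|\sinh\omega|\ge|\omega|/2$. If $|\omega|>1$, then $\operatorname{Re}\omega=|\omega|-\rho(\operatorname{Im}\xi)^2\ge1/2$. Hence, on the strip,
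$$|\sinh\omega|\gtrsim|\omega|\wedge1,\qquad|\tanh(\omega/2)|\lesssim|\omega|\wedge1.$$
Also $e^{\ell|\operatorname{Im}\xi|}\le n^{4\delta}$ there, and $\lambda n^{4\delta}\to0$. This gives $|1-\Lambda(\xi)|\lesssim\lambda n^{4\delta}(\ell^2|\xi|^2\wedge1)$. Thus $\Psi$ is analytic on the strip, and
$$|\Psi(\xi)|\lesssim\rho|\xi|^2+\lambda\ell^2n^{4\delta}/\rho . \tag{16}$$
The last term tends to zero by the choice of $\delta$.

Define
$$g(y)=\frac1{2\pi}\int_{\mathbb R}e^{-i\xi y-\xi^2/4}\Psi(\xi)\,d\xi .$$
This function is real because $\Psi$ is real and even on $\mathbb R$. Shift the contour to $\mathbb R-2iw$, where $|w|\le y_n$. By (16),
$$|g(y)|\le o(1)\,e^{w^2-2wy},$$
uniformly in $y$ and $w$. Let $\varphi_v$ denote the $\mathcal N(0,v)$ density. Choosing $w=y$ for $|y|\le y_n$, and $w=y_n\operatorname{sgn}y$ otherwise, gives
$$|g|\le\varphi_{1/2}\ \text{ on }[-y_n,y_n],\qquad\int_{|y|>y_n}|g|\lesssim n^{-4}. \tag{17}$$
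In particular $g$ is integrable, and its Fourier transform is $e^{-\xi^2/4}\Psi(\xi)$.

*Step 2: the continuous model.* Let $U_i$ be $\sqrt n$ times the increment of $W$ over the first half of the $i$th interval. At the midpoint of the interval, use independent randomization to draw a sign $S_i\in\{-1,1\}$ with
$$E[S_i\mid U_i=y]=1_{\{|y|\le y_n\}}\,g(y)/\varphi_{1/2}(y).$$
This is possible by (17). Let $X^1=\int\sqrt c\,dW$, where $c$ is given by (13) with $z_i=\rho S_i$. The Hölder constant of $c$ is at most $16\rho n^\alpha\to0$.

The normalized increments of $X^1$ are i.i.d. Given $(U_i,S_i)$, the $i$th one has law $\mathcal N(U_i,\frac12+\rho S_i)$. By (17), the law of $(U_i,S_i)$ is within $O(n^{-4})$ in total variation of the signed measure with density $\frac12(\varphi_{1/2}\pm g)$ on $\mathbb R\times\{\pm1\}$. Under this signed measure, the normalized increment has Fourier transform
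$$e^{-\xi^2/2}\big(\cosh\omega-\Psi(\xi)\sinh\omega\big)=e^{-\xi^2/2}\Lambda(\xi).$$
So the observation laws of $X^0$ and $X^1$ are within distance $O(n^{-3})$.

*Step 3: separation.* The $S_i$ are i.i.d. with mean $\Psi(0)+O(n^{-4})$. Therefore
$$C(X^1)-1=\frac\rho n\sum_{i=1}^nS_i=\lambda\ell^2+O_P(\rho n^{-1/2}).$$
The main term is $\lambda\ell^2=\delta^{2\gamma}(\log n/n)^\gamma$. It dominates the error because $\gamma\le1/2$. The two-point bound completes the proof of (a). ∎

### 5.3 The upper bound in (b)

Put $\varepsilon=n^{-\gamma}\ge\sqrt\Delta$ and $\zeta_i=\sqrt n\,(|X_{i\Delta}-X_{(i-1)\Delta}|\wedge1)$. We use a capped version of the bipower variation of [2]:
$$\widehat C=\frac\pi2\,\Delta\sum_{i=1}^{n-1}\zeta_i\zeta_{i+1}.$$

Write $E_i$ for conditional expectation at time $i\Delta$. Let $\bar X$ be $X^c$ plus the compensated jumps of size at most 1. For fixed $i$ and $0\le v\le1$, put
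$$Z_v=\sqrt n\,(\bar X_{(i-1+v)\Delta}-\bar X_{(i-1)\Delta}).$$
A jump larger than 1 occurs in the interval with conditional probability at most $A\Delta$. Since $(|x|-1)_+\le x^2$, we get
$$E_{i-1}\zeta_i^2\lesssim1,\qquad E_{i-1}\big|\zeta_i-|Z_1|\big|\lesssim\sqrt\Delta . \tag{18}$$

Let $\sigma>0$ be bounded and $\mathcal F_{(i-1)\Delta}$-measurable, with $|c_t-\sigma^2|\lesssim\varepsilon$ on the interval. We claim that
$$E_{i-1}\zeta_i=\sigma\sqrt{2/\pi}+O(\varepsilon/\sigma). \tag{19}$$

To see this, put $\sigma_v=\sigma\sqrt{1-v}$ and $\Theta(v,x)=\int|x+\sigma_vz|\,\varphi_1(z)\,dz$. Then
$$\Theta_v+\tfrac12\sigma^2\Theta_{xx}=0,\qquad|\Theta_x|\le1,\qquad|\Theta_{xx}|\le1/\sigma_v .$$
Consequently,
$$|\Theta(v,x+y)-\Theta(v,x)-y\Theta_x(v,x)|\lesssim|y|\wedge(y^2/\sigma_v)\lesssim|y|^r/\sigma_v .$$
The jump kernel of $Z$ has $r$th absolute moment at most $A\Delta n^{r/2}=A\varepsilon$. Apply Itô's formula to $\Theta(v,Z_v)$ and let $v\uparrow1$. This gives
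$$\big|E_{i-1}|Z_1|-\sigma\sqrt{2/\pi}\big|\lesssim\varepsilon\int_0^1\frac{dv}{\sigma_v}=\frac{2\varepsilon}\sigma .$$
Together with (18), this proves (19).

Since $\alpha\ge\gamma$, we may use $\sigma^2=c_{(i-1)\Delta}+\varepsilon$ on both intervals $i$ and $i+1$. As $\varepsilon^2/\sigma^2\le\varepsilon$, two applications of (19) give
$$\tfrac\pi2E_{i-1}(\zeta_i\zeta_{i+1})=c_{(i-1)\Delta}+O(\varepsilon).$$
The conditionally centered products have bounded second moments by (18). They are martingale differences along the even indices and along the odd indices. Hence $E|\widehat C-C|\lesssim\varepsilon+\sqrt\Delta\lesssim n^{-\gamma}$.

### 5.4 The lower bound in (b)

As in Liu [10], we let jumps that depend on the current position imitate extra Gaussian variance. Work first on a unit time interval, with $\varepsilon=n^{-\gamma}$.

For $v\in[1/2,1]$, put $d_v=\varphi_{v+\varepsilon}-\varphi_v$. This function is even. It is negative exactly on an interval $(-x_v,x_v)$ with $x_v^2\le v+\varepsilon$. Its positive and negative parts satisfy
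$$d_v^-\le\varepsilon\varphi_v,\qquad\int d_v^+\asymp\varepsilon,\qquad\int x^2d_v^+(x)\,dx\lesssim\varepsilon .$$

Given a Brownian path $W$, draw a time $T$ with subprobability density $2d_v^-(W_v)/\varphi_v(W_v)$ on $[1/2,1]$. With the remaining probability there is no jump. At time $T$, draw $\zeta>x_T$ with density proportional to $d_T^+$. Let the process jump from $W_T$ to $\pm\zeta$ with probabilities $(1\pm W_T/\zeta)/2$. Before and after $T$, it moves with $W$.

The jump has conditional mean zero, bounded conditional second moment, and intensity $O(\varepsilon)$. Since $d_v^-$ is even, the jumps at time $v$ remove density $2d_v^-$ and deposit density $2d_v^+$. The terminal characteristic function is therefore
$$e^{-\xi^2/2}+\int_{1/2}^12\,\widehat{d_v}(\xi)\,e^{-(1-v)\xi^2/2}\,dv=e^{-(1+\varepsilon)\xi^2/2}.$$

Concatenate $n$ independent copies, scaling time by $\Delta$ and space by $\sqrt\Delta$. The result is a martingale with $c\equiv1$ and $\int|x|^rF_t(dx)\lesssim n^\gamma\varepsilon=1$. Its observations have the same law as those of $\sqrt{1+\varepsilon}\,W$. So $\varepsilon$ is a lower rate. ∎

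## References

1. C. Amorino and A. Gloter. Unbiased truncated quadratic variation for volatility estimation in jump diffusion processes. *Stochastic Process. Appl.* 130 (2020).
2. O. E. Barndorff-Nielsen and N. Shephard. Power and bipower variation with stochastic volatility and jumps. *J. Financial Econometrics* 2 (2004).
3. B. C. Boniece, J. E. Figueroa-López and Y. Han. Efficient integrated volatility estimation in the presence of infinite variation jumps via debiased truncated realized variations. arXiv:2209.10128.
4. L. Breiman. On some limit theorems similar to the arc-sin law. *Theory Probab. Appl.* 10 (1965).
5. A. D. Bull. Near-optimal estimation of jump activity in semimartingales. *Ann. Statist.* 44 (2016), 58–86.
6. J. Jacod and P. Protter. *Discretization of Processes*. Springer, 2012.
7. J. Jacod and M. Reiß. A remark on the rates of convergence for integrated volatility estimation in the presence of jumps. *Ann. Statist.* 42 (2014), 1131–1144.
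8. J. Jacod and V. Todorov. Efficient estimation of integrated volatility in presence of infinite variation jumps. *Ann. Statist.* 42 (2014), 1029–1069.
9. C. Klüppelberg, A. Lindner and R. Maller. A continuous-time GARCH process driven by a Lévy process: stationarity and second-order behaviour. *J. Appl. Probab.* 41 (2004).
10. Y. Liu. Volatility of volatility and leverage under infinite-variation jumps: a square-root law. arXiv:2612.00542 (2026).
11. C. Mancini. Non-parametric threshold estimation for models with stochastic diffusion coefficient and jumps. *Scand. J. Statist.* 36 (2009).
12. F. Mies. Rate-optimal estimation of the Blumenthal–Getoor index of a Lévy process. *Electron. J. Statist.* 14 (2020).
13. V. Todorov and G. Tauchen. Limit theorems for power variations of pure-jump processes with application to activity estimation. *Ann. Appl. Probab.* 21 (2011), 546–588.
14. L. Zhang, P. A. Mykland and Y. Aït-Sahalia. A tale of two time scales: determining integrated volatility with noisy high-frequency data. *J. Amer. Statist. Assoc.* 100 (2005).
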